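\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,cite}

\newcounter{sect}
\newcommand{\sect}[1]{\par\vspace{0.9cm}\refstepcounter{sect}%
\centerline{\large\bf \arabic{sect}. #1}\nopagebreak\vspace{0.6cm}\nopagebreak}
\numberwithin{equation}{sect}
\newtheorem{theorem}{Theorem}
\newtheorem{satz}{Theorem}[sect]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{koro}[satz]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.}}{\hfill$\blacksquare$\par\vspace{0.3cm}}
\newcommand{\bc}[1]{\textbf{\cite{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ko}{\mathcal{K}^n_{\mathrm{o}}}
\newcommand{\Gr}{\mathrm{Gr}_{k,n}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\sloppy

\begin{center}
{\LARGE Crofton Measures and the\\[0.2cm] Isomorphic Shephard Problem}
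\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize{\bf Abstract.} The best constant in the isomorphic Shephard problem for $k$-dimensional projections in $\R^n$ is shown to have order $\sqrt{\min\{k,\log(en/k)\}}$. The largest normalized affine quermassintegral has the same order, which is attained by simplices. This answers questions of Giannopoulos and Koldobsky and of Dafnis and Paouris in the negative. A reverse isoperimetric inequality for Minkowski valuations follows.
\end{quote}

\sect{Introduction}

What the shadows of a convex body reveal about its volume is one of the basic questions of geometric tomography. In 1964, Shephard \bc{Shephard} asked whether, of two origin-symmetric bodies, the one with smaller hyperplane projections must have smaller volume. Petty \bc{Petty} and Schneider \bc{Schneider67} showed that this fails in dimensions $n\geq 3$. Ball \bc{Ball} then determined the extent of the failure: the ratio of the volumes can be of order $\sqrt{n}$,	and no larger. For projections of any dimension $k \geq 2$, counterexamples were given by Goodey and Zhang \bc{GZ}. In this article we determine the extent of the failure for every $k$, on the scale of volume radii.

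Let $\Ko$ be the set of convex bodies in $\R^n$, $n \geq 2$, with non-empty interior, and let $\Gr$ be the Grassmannian of $k$-dimensional subspaces. We write $K|E$ for the orthogonal projection of $K$ onto $E\in\Gr$. The {\it volume radius} of an $m$-dimensional body $K$ is
\[r(K)=(\vol_m(K)/\kappa_m)^{1/m},\]
where $\kappa_m$ is the volume of the $m$-dimensional Euclidean unit ball. The letters $c$ and $C$ denote positive absolute constants whose values may change from one occurrence to the next.

\vspace{0.3cm}
\noindent{\bf Problem A} (Giannopoulos and Koldobsky \bc{GK}) \emph{Let $S_{n,k}$ be the least number such that, for all $K,L\in\Ko$,
\[\vol_k(K|E)\leq \vol_k(L|E)\ \mbox{ for all } E\in\Gr \quad\mbox{implies}\quad r(K)\leq S_{n,k}\,r(L).\]
Is $S_{n,k}$ bounded by an absolute constant?}
\vspace{0.3cm}

In \bc{GK}, where projections are indexed by their codimension, it is shown that $S_{n,k}\leq C\log n$ and $S_{n,k}\leq C\sqrt{n/k}\,\log(en/k)$. We know of no earlier lower bound that tends to infinity. For integers $1\leq k\leq n$, put
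\[\lambda_{n,k}=\sqrt{\log(en/k)} \qquad\mbox{and}\qquad \ell_{n,k}=\min\{\sqrt{k},\lambda_{n,k}\}.\]
Both numbers are at least $1$. Our first two results show that $S_{n,k}$ has order $\ell_{n,k}$.

\begin{theorem}\label{thm1}
Let $1\leq k\leq n-1$ and $K,L\in\Ko$. If $\vol_k(K|E)\leq \vol_k(L|E)$ for all $E\in\Gr$, then
\[r(K)\leq C\,\ell_{n,k}\,r(L).\]
\end{theorem}

\begin{theorem}\label{thm2}
For every $n\geq 2$ there is an origin-symmetric polytope $P\in\Ko$ with at most $6n$ vertices such that, for all $1\leq k\leq n-1$ and all $E\in\Gr$,
\[r(P|E)\geq c\,\ell_{n,k}\,r(P).\]
\end{theorem}

Comparing $P$ with a ball gives $S_{n,k}\geq c\,\ell_{n,k}$. Problem A therefore has a negative answer, even for symmetric bodies, and $\max_k S_{n,k}$ has order $\sqrt{\log n}$. A corresponding result for central sections is given in Section 6.

Both theorems rest on estimates for the {\it affine quermassintegrals} of Lutwak \bc{Lutwak84,Lutwak88}. We normalize them by
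\[A_k(K)=\left(\int_{\Gr} r(K|E)^{-kn}\,dE\right)^{-1/kn},\]
where $dE$ denotes the rotation invariant probability measure. Grinberg \bc{Grinberg} proved that $A_k(K)/r(K)$ is affinely invariant. Lutwak conjectured that this ratio is at least $1$. This was shown up to a constant by Paouris and Pivovarov \bc{PP} and in full by E.~Milman and Yehudayoff \bc{MY}. The reverse question reads as follows.

\vspace{0.3cm}
\noindent{\bf Problem B} (Dafnis and Paouris \bc{DP}) \emph{Does $A_k(K)\leq C\,r(K)$ hold for all $K\in\Ko$ and all $1\leq k\leq n-1$?}
\vspace{0.3cm}

For $k=1$ the answer is yes by the Bourgain--Milman inequality \bc{BM}, and for $k=n-1$ it is yes by Zhang's projection inequality \bc{Zhang}. Dafnis and Paouris proved the inequality with $C$ replaced by $C\log n$, and also with $C$ replaced by $C(n/k)\lambda_{n,k}$. Chasapis and Skarmogiannis \bc{CS} confirmed it for several classes of random polytopes and studied upper bounds for the cross-polytope. It turns out that the cross-polytope is a counterexample.

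\begin{theorem}\label{thm3}
If $1\leq k\leq n-1$ and $K\in\Ko$, then
\[A_k(K)\leq C\,\ell_{n,k}\,r(K).\]
If $K$ is a simplex or a cross-polytope, then $A_k(K)\geq c\,\ell_{n,k}\,r(K)$.
\end{theorem}

Thus simplices maximize every normalized affine quermassintegral up to an absolute factor. The exact maximizers are not determined here.

Schuster \bc{Schuster} represented even Minkowski valuations by Crofton measures and thereby reduced inequalities for them to statements about projection functions. Crofton measures also appear here. The hypothesis of Problem A is tested against valuations with positive Crofton measures, and the best such test is the affine quermassintegral (Section 3). In \bc{Schuster}, functions on the Grassmannian are lifted to matrices and then read from the other side. Similarly, we regard the row space of a matrix as a configuration of its columns. For a simplex, the columns can be integrated out one at a time (Section 4). This is the main new step. Theorem \ref{thm2} is deduced from it by an affine variant of Szarek's volume ratio argument \bc{Szarek}, applied to Gluskin's random polytopes \bc{Gluskin}.

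The upper bounds in Section 5 use Bobkov's Gaussian position \bc{Bobkov} and Eldan's stochastic localization \bc{Eldan}. Comparing norms through localization is an idea of Eldan and Lehec \bc{EL}; see also Bizeul and Klartag \bc{BK}. To our recollection, these two tools are combined in a recent preprint of Paouris and Pathak \bc{PPa} on the sharp reverse Urysohn inequality, which may also contain the estimate (\ref{up1}) below. We claim no novelty for that estimate and include a full proof. In Section 7 we return to Minkowski valuations.

\sect{Background material}

This section fixes notation and lists the classical results that we use. General references are \bc{SchneiderBook} for convex bodies and \bc{AGM} for their asymptotic theory.

We write $B$ for the Euclidean unit ball, $h(K,\cdot)$ for the support function of $K$, and $K^\circ$ for its polar body. Let $\gamma_n$ be the standard Gaussian measure and $G$ a random vector with this law. The Gaussian width of a bounded set $K$ is $w(K)=\E\sup_{x\in K}G\cdot x$. For $p\neq0$, put
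\[M_{k,p}(K)=\left(\int_{\Gr}r(K|E)^{kp}\,dE\right)^{1/kp}.\]
This quantity increases with $K$ and with $p$, and $A_k=M_{k,-n}$. The inequalities of Urysohn and Aleksandrov give
\begin{equation}\label{alek}
r(K)\leq M_{k,1}(K)\leq M_{1,1}(K)\leq C\,w(K)/\sqrt{n}.
\end{equation}
The Rogers--Shephard inequality implies $r(K-K)\leq 4\,r(K)$. For origin-symmetric $K$, the Bourgain--Milman and Blaschke--Santal\'o inequalities state that
\begin{equation}\label{bs}
c\leq r(K)\,r(K^\circ)\leq 1.
\end{equation}
We also need the following four theorems.
\begin{enumerate}
\item[(a)] (V.~Milman \bc{Milman}) For every origin-symmetric $K\in\Ko$ there is $T\in\SL(n)$ such that $TK$ is covered by at most $e^{Cn}$ translates of $r(K)B$.
\item[(b)] (Sudakov; see \bc{AGM}) A subset of a bounded set $K$ whose points are at mutual distance at least $t$ has at most $\exp(Cw(K)^2/t^2)$ elements.
\item[(c)] (Royen \bc{Royen}) If $\gamma$ is a centered Gaussian measure and $K_1,\ldots,K_m$ are origin-symmetric closed convex sets, then $\gamma(\bigcap_j K_j)\geq\prod_j\gamma(K_j)$.
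\item[(d)] (Rogers and Shephard \bc{RS}) If the points of a bounded set move parallel to a fixed line, with constant and bounded speeds, then the volume of their convex hull is a convex function of time.
\end{enumerate}

By Stirling's formula, $c/\sqrt{m}\leq\kappa_m^{1/m}\leq C/\sqrt{m}$. Let $\chi_m$ be the length of a standard Gaussian vector in $\R^m$. Then $\E\chi_m^{-q}=2^{-q/2}\Gamma(\frac{m-q}{2})/\Gamma(\frac m2)$ for $q<m$. Stirling's formula at $q=m-1$ and the monotonicity of moments yield
\begin{equation}\label{chi}
\E\chi_m^{-q}\leq (C/\sqrt{m})^q,\qquad m\geq 2,\quad 0<q\leq m-1.
\end{equation}
Since $n!\geq(n/e)^n$, the geometric mean of the $j$ largest of the numbers $1,\ldots,n$ is at least $n/e$, for every $j$.

The last tool is a covering estimate obtained by Maurey's empirical method (cf.\ \bc{CP}).

\begin{lem}\label{maurey}
Let $1\leq k\leq n$ and let $z_1,\ldots,z_{3n}\in\R^k$ have length at most $\sqrt{20k}$. Then $\conv\{\pm z_j\}$ is covered by at most $e^{8k}$ balls of radius $\sqrt{20}\,\ell_{n,k}$.
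\end{lem}
\begin{proof}
Write $\lambda=\lambda_{n,k}$. If $k\leq\lambda^2$, one ball suffices. Otherwise let $m=\lceil k/\lambda^2\rceil$, so that $m\leq 2k/\lambda^2$ and $m\leq n$. Each point $z$ of the convex hull is the expectation of a random vector with values in $\{\pm z_j\}$. The average of $m$ independent copies has mean square distance at most $20k/m\leq20\lambda^2$ from $z$. The number of possible averages is at most
\[\binom{6n+m-1}{m}\leq\left(\frac{7en}{m}\right)^m\leq\big(7\lambda^2e^{\lambda^2}\big)^m\leq e^{4\lambda^2m}\leq e^{8k}.\]
\end{proof}

\sect{Crofton measures and affine quermassintegrals}

Here we describe $A_k$ in terms of valuations and rewrite integrals over $\Gr$ as integrals over matrices. Throughout, $1\leq k\leq n-1$.

A positive continuous function $f$ on $\Gr$ defines a continuous, translation invariant and even valuation of degree $k$ by
\[\phi_f(K)=\frac{1}{\kappa_k}\int_{\Gr}\vol_k(K|E)\,f(E)\,dE.\]
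In the terminology of \bc{Schuster}, $\kappa_k^{-1}f(E)\,dE$ is a {\it Crofton measure} for $\phi_f$. We call $f$ {\it normalized} if $\int f^{n/(n+1)}\,dE=1$.

\begin{lem}\label{envelope}
If $K\in\Ko$, then $A_k(K)^k$ is the minimum of $\phi_f(K)$ over all normalized $f$.
\end{lem}
\begin{proof}
Put $v(E)=r(K|E)^k$. For normalized $f$, H\"older's inequality gives
\[1=\int (fv)^{\frac{n}{n+1}}\,v^{-\frac{n}{n+1}}\,dE\leq\phi_f(K)^{\frac{n}{n+1}}A_k(K)^{-\frac{kn}{n+1}}.\]
The function $f=A_k(K)^{k(n+1)}v^{-(n+1)}$ is normalized and gives equality.
\end{proof}

\begin{satz}\label{gmy}\emph{(Grinberg \bc{Grinberg}; E.~Milman and Yehudayoff \bc{MY})}
For $K\in\Ko$, the ratio $A_k(K)/r(K)$ is invariant under invertible affine maps and is at least $1$.
\end{satz}

Let $\Theta$ be a $k\times n$ matrix of rank $k$ with row space $E$. Then
\begin{equation}\label{rows}
\vol_k(\Theta K)=\det(\Theta\Theta^{\mathrm T})^{1/2}\,\vol_k(K|E).
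\end{equation}
For a $k\times(n-k)$ matrix $X$, let $\Theta_X=(I_k,X)$. For integers $p>k$, put
\[\beta_p=\int_{\R^k}(1+|x|^2)^{-p/2}\,dx=\pi^{k/2}\,\frac{\Gamma(\frac{p-k}{2})}{\Gamma(\frac p2)},\qquad Z_{n,k}=\prod_{p=k+1}^n\beta_p.\]

\begin{lem}\label{chart}
If $K\in\Ko$ and $q>0$, then
\begin{equation}\label{chartf}
M_{k,-q}(K)^{-kq}=\frac{1}{Z_{n,k}}\int r(\Theta_XK)^{-kq}\,\det(I_k+XX^{\mathrm T})^{(q-n)/2}\,dX.
\end{equation}
Moreover,
\begin{equation}\label{Z}
(2\pi/n)^{k(n-k)/2}\leq Z_{n,k}\leq(C/\sqrt{n})^{k(n-k)}.
\end{equation}
\end{lem}
\begin{proof}
Let $(G_1,G_2)$ be a $k\times n$ matrix with independent standard Gaussian entries, where $G_1$ is square. Its row space is uniformly distributed on $\Gr$ and equals the row space of $\Theta_X$ for $X=G_1^{-1}G_2$. With $S=I_k+XX^{\mathrm T}$, the density of $X$ is proportional to
\[\int|\det G_1|^{n-k}\exp\big(-\tfrac12\tr(G_1SG_1^{\mathrm T})\big)\,dG_1,\]
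and hence to $(\det S)^{-n/2}$. For positive definite $S$ we have
\[\int_{\R^k}\det(S+xx^{\mathrm T})^{-p/2}\,dx=\beta_p\,(\det S)^{-(p-1)/2}.\]
Integrating out the columns of $X$ in turn shows that the normalizing constant is $Z_{n,k}$. Now (\ref{chartf}) follows from (\ref{rows}).

Since $1+t\leq e^t$, we have $\beta_p\geq(2\pi/p)^{k/2}$. On the other hand, $\beta_p=(2\pi)^{k/2}\,\E\chi_p^{-k}\leq(C/\sqrt p)^k$ by (\ref{chi}). Multiplying these bounds gives (\ref{Z}).
\end{proof}

\begin{lem}\label{gauss}
Let $\Theta$ be a $k\times n$ matrix with independent standard Gaussian entries. If $K\in\Ko$ and $0<q\leq n-k$, then
\[\E\,r(\Theta K)^{-kq}\leq\left(\frac{C}{\sqrt n\,M_{k,-q}(K)}\right)^{kq}.\]
\end{lem}
\begin{proof}
The row space of $\Theta$ is uniformly distributed and independent of $\Theta\Theta^{\mathrm T}$. By Gram--Schmidt orthogonalization, $\det(\Theta\Theta^{\mathrm T})^{1/2}$ is distributed as a product of independent variables $\chi_{n-k+1},\ldots,\chi_n$. Apply (\ref{rows}) and (\ref{chi}).
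\end{proof}

\sect{Projections of simplices}

In this section we prove the lower bound of Theorem \ref{thm3}. When $q=n$, the determinant in (\ref{chartf}) disappears. For a simplex, the remaining integrand is a power of the volume of a convex hull, so we first study the effect of adding one point.

For a convex body $D\subseteq\R^k$ and $x\in\R^k$, write $[D,x]=\conv(D\cup\{x\})$. For integers $p>k$, put
\[J_p=\kappa_k^{\,p-1}\int_{\R^k}\vol_k([B,x])^{-p}\,dx.\]
The next lemma is proved by the usual argument with shadow systems. It is a close relative of the Orlicz projection inequality of Lutwak, Yang, and Zhang \bc{LYZ}.

\begin{lem}\label{onepoint}
If $D\subseteq\R^k$ is a convex body with non-empty interior and $p>k$, then
\[\int_{\R^k}\vol_k([D,x])^{-p}\,dx\leq J_p\,\vol_k(D)^{-(p-1)}.\]
\end{lem}
\begin{proof}
Denote the left hand side by $F(D)$ and fix a unit vector $u$. Move the chords of $D$ parallel to $u$ at constant speeds. This gives bodies $D_t$, $t\in[-1,1]$, such that $D_1=D$, $D_{-1}$ is the reflection of $D$ in $u^\bot$, and $D_0$ is the Steiner symmetral. For $y\in u^\bot$, the function
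\[g(t,s)=\vol_k([D_t,y+su])\]
is convex along every line, by (d) of Section 2. It also satisfies $g(-1,s)=g(1,-s)$.

Fix $v>0$ and let $I$ be the interval $\{s:g(1,s)\leq v\}$. If $s_1,s_2\in I$, then
\[g\big(0,\tfrac{s_1-s_2}{2}\big)\leq\tfrac12g(1,s_1)+\tfrac12g(-1,-s_2)\leq v.\]
So $\{s:g(0,s)\leq v\}$ contains $\frac12(I-I)$ and is at least as long as $I$. By Fubini's theorem, the volume of $\{x:\vol_k([D,x])\leq v\}$ does not decrease when $D$ is replaced by $D_0$. As this holds for every $v$, we get $F(D_0)\geq F(D)$.

A suitable sequence of successive Steiner symmetrals of $D$ converges to $r(D)B$. Since $F$ is decreasing under inclusion, $F(D)\leq F(\rho B)=\rho^{k-kp}F(B)$ for every $\rho<r(D)$. Let $\rho\to r(D)$.
\end{proof}

\begin{lem}\label{Jp}
For $p>k$ we have $J_p\leq(C\sqrt k/\ell_{p,k})^k$.
\end{lem}
\begin{proof}
If $D$ is a polytope, then $[D,x]$ arises from $D$ by adding pyramids over the facets visible from $x$. Hence
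\[\vol_k([D,x])=\vol_k(D)+\frac1k\int_{S^{k-1}}(x\cdot u-h(D,u))_+\,dS_{k-1}(D,u),\]
where $S_{k-1}(D,\cdot)$ is the surface area measure. By continuity, this also holds for $D=B$. Let $U$ be uniformly distributed on $S^{k-1}$ and put $\psi(R)=\E(RU_1-1)_+$. Then
\begin{equation}\label{Jint}
J_p=\int_0^\infty kR^{k-1}(1+\psi(R))^{-p}\,dR.
\end{equation}

Write $\ell=\ell_{p,k}$, so that $1\leq\ell\leq\sqrt k$ and $k/p\leq e^{1-\ell^2}$. Represent $U$ as $G/|G|$. The events $\{G_1\geq\ell\}$ and $\{G_2^2+\cdots+G_k^2\leq2k\}$ are independent. Their probabilities are at least $(2\pi)^{-1/2}e^{-\ell^2-1}$ and $\frac12$, respectively. On their intersection, $U_1\geq\ell/\sqrt{\ell^2+2k}\geq\ell/\sqrt{3k}$. Therefore, for $R_0=40\sqrt{3k}/\ell$,
\[\psi(R_0)\geq\frac{39}{2e\sqrt{2\pi}}\,e^{-\ell^2}\geq e^{1-\ell^2}\geq\frac kp.\]
Since $\psi$ is convex and $\psi(0)=0$, we have $\psi(R)\geq kR/(pR_0)$ for $R\geq R_0$. Consequently,
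\[J_p\leq R_0^k+\int_0^\infty kR^{k-1}\left(1+\frac{kR}{pR_0}\right)^{-p}dR
=R_0^k+\left(\frac{pR_0}{k}\right)^k\binom{p-1}{k}^{-1}.\]
Finally, $\binom{p-1}{k}\geq(\frac{p-1}{k})^k$ and $(\frac{p}{p-1})^k\leq e$, so $J_p\leq(1+e)R_0^k$.
\end{proof}

Let $\Delta^n=\conv\{o,e_1,\ldots,e_n\}$. Its volume radius is $(n!\,\kappa_n)^{-1/n}\leq C/\sqrt n$.

\begin{satz}\label{simplex}
If $1\leq k\leq n-1$, then $A_k(\Delta^n)\geq c\,\ell_{n,k}/\sqrt n$.
\end{satz}
\begin{proof}
Let $x_{k+1},\ldots,x_n$ be the columns of $X$. Then
\[\Theta_X\Delta^n=\conv(\Delta^k\cup\{x_{k+1},\ldots,x_n\}).\]
Apply Lemma \ref{onepoint} to the variable $x_n$ with $p=n$, then to $x_{n-1}$ with $p=n-1$, and so on, down to $x_{k+1}$ with $p=k+1$. Since $\vol_k(\Delta^k)=1/k!$, this gives
\begin{equation}\label{iter}
\int\vol_k(\Theta_X\Delta^n)^{-n}\,dX\leq(k!)^k\prod_{p=k+1}^nJ_p.
\end{equation}
By Lemmas \ref{chart} and \ref{Jp},
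\begin{align*}
A_k(\Delta^n)^{-kn}&\leq\frac{\kappa_k^n\,(k!)^k}{Z_{n,k}}\prod_{p=k+1}^nJ_p
\leq C^{kn}\,k^{-kn/2}\,k^{k^2}\,(kn)^{k(n-k)/2}\prod_{p=k+1}^n\ell_{p,k}^{-k}\\
&=C^{kn}\,k^{k^2/2}\,n^{k(n-k)/2}\prod_{p=k+1}^n\ell_{p,k}^{-k}
\leq(C\sqrt n)^{kn}\prod_{p=k+1}^n\ell_{p,k}^{-k}.
\end{align*}
It remains to estimate the last product. For $k<p\leq n$,
\[\lambda_{n,k}^2=\lambda_{p,k}^2+\log(n/p)\leq\lambda_{p,k}^2\,(1+\log(n/p))\leq\lambda_{p,k}^2\,n/p,\]
and hence $\ell_{p,k}^2\geq\ell_{n,k}^2\,p/n$. For $p\leq k$ we have $1\geq\ell_{n,k}^2\,p/n$, because $\log(en/k)\leq n/k$. Thus
\[\prod_{p=k+1}^n\ell_{p,k}^2\geq\ell_{n,k}^{2n}\,\frac{n!}{n^n}\geq\big(\ell_{n,k}^2/e\big)^n,\]
and the theorem follows.
\end{proof}

\noindent{\bf Remark} For fixed $k$, the argument is asymptotically exact. Restricting all columns to $\Delta^k$ shows that the integral in (\ref{iter}) is at least $(k!)^k$. By (\ref{Jint}) and dominated convergence, $J_p\to1$ as $p\to\infty$. Moreover, $\beta_p\sim(2\pi/p)^{k/2}$. Stirling's formula therefore yields
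\[\lim_{n\to\infty}\frac{A_k(\Delta^n)}{r(\Delta^n)}=\frac{2\pi}{\kappa_k^{1/k}}.\]
The right hand side grows like $\sqrt k$, which already settles Problem B.

\sect{The Gaussian position}

We turn to the upper bounds. Let $K\in\Ko$ be origin-symmetric. We say that $K$ is in {\it Gaussian position} if $r(K^\circ)=\sqrt n$ and $\gamma_n(K^\circ)\geq\gamma_n(TK^\circ)$ for all $T\in\SL(n)$. Since $\gamma_n(TK^\circ)\to0$ as $T$ leaves every compact subset of $\SL(n)$, each origin-symmetric body has a linear image in this position. For such a body, (\ref{bs}) gives
\begin{equation}\label{rK}
r(K)\geq c/\sqrt n.
\end{equation}
The first lemma is due to Bobkov \bc{Bobkov}.

\begin{lem}\label{bobkov}
Let $K$ be in Gaussian position and let $\nu$ be $\gamma_n$ conditioned on $K^\circ$. Then $\gamma_n(K^\circ)\geq e^{-Cn}$, and the covariance matrix of $\nu$ is $\sigma^2I_n$ for some $\sigma\geq c$.
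\end{lem}
\begin{proof}
By (a) of Section 2, there are $T\in\SL(n)$ and a translate of $\sqrt nB$ that contains at least the fraction $e^{-Cn}$ of the volume of $TK^\circ$. By symmetry and the Brunn--Minkowski inequality, $\sqrt nB$ itself has this property. The Gaussian density on $\sqrt nB$ is at least $(2\pi e)^{-n/2}$. Hence $\gamma_n(K^\circ)\geq\gamma_n(TK^\circ)\geq e^{-Cn}$.

Differentiating $\gamma_n(e^{tS}K^\circ)$ at $t=0$ gives $\int Sx\cdot x\,d\nu=0$ for every traceless $S$. So the covariance matrix is scalar. The density of $\nu$ is at most $e^{Cn}$, so its entropy is at least $-Cn$. This entropy is at most $\frac n2\log(2\pi e\sigma^2)$, the entropy of the Gaussian measure with the same covariance. Thus $\sigma\geq c$.
\end{proof}

We recall the stochastic localization of $\nu$ in the form given in \bc{LV}. Let $W_t$ be a standard Brownian motion in $\R^n$. There is an adapted process of probability measures $\nu_t$, with $\nu_0=\nu$, whose densities with respect to $\nu$ are proportional to $\exp(\theta_t\cdot x-t|x|^2/2)$. Their barycenters $a_t$ and covariance matrices $\Sigma_t$ satisfy
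\begin{equation}\label{sl}
da_t=\Sigma_t\,dW_t,\qquad d\Sigma_t=\sum_{j=1}^nH_{j,t}\,dW_t^j-\Sigma_t^2\,dt,
\end{equation}
where $H_{j,t}=\int y_j\,yy^{\mathrm T}\,d\nu_t(x)$ and $y=x-a_t$. Each $\nu_t$ has a log-concave density with respect to $\gamma_n$. The Brascamp--Lieb inequality \bc{BL} therefore gives
\begin{equation}\label{poinc}
\mathrm{Var}_{\nu_t}(f)\leq\int|\nabla f|^2\,d\nu_t
\end{equation}
for smooth $f$. In particular, $\Sigma_t\leq I_n$ and $\sigma\leq1$.

\begin{lem}\label{local}
If $K$ is in Gaussian position, $t>0$ and $0<s\leq n$, then
\[w(K\cap tB)\leq C\sqrt{\log(en/s)}+t\sqrt s.\]
\end{lem}
\begin{proof}
We reserve $t$ for the radius and write $\xi$ for time. First we show that
\begin{equation}\label{third}
\sum_jH_{j,\xi}^2\leq4I_n.
\end{equation}
For a unit vector $v$, put $Q=\int(y\cdot v)\,yy^{\mathrm T}\,d\nu_\xi$. Then $\sum_j|H_{j,\xi}v|^2=\|Q\|^2$, where $\|\cdot\|$ is the Hilbert--Schmidt norm. The function $y\cdot v$ has mean zero and variance at most $1$. By the Cauchy--Schwarz inequality and (\ref{poinc}),
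\[\|Q\|^2=\int(y\cdot v)(Qy\cdot y)\,d\nu_\xi\leq\mathrm{Var}_{\nu_\xi}(Qy\cdot y)^{1/2}\leq2\,\tr(Q^2\Sigma_\xi)^{1/2}\leq2\|Q\|.\]
This proves (\ref{third}).

Let $N_\xi=\Sigma_\xi-\Sigma_0+\int_0^\xi\Sigma_\eta^2\,d\eta$ be the martingale part of $\Sigma_\xi$. It is bounded on bounded time intervals, and $\Sigma_\xi\geq(\sigma^2-\xi)I_n+N_\xi$. For symmetric matrices $X$ and $H$, the second derivative of $\tr\,e^X$ in the direction $H$ is at most $\tr(e^XH^2)$. Indeed, in an eigenbasis of $X$ this follows from $\frac{e^a-e^b}{a-b}\leq\frac{e^a+e^b}{2}$. It\^o's formula, (\ref{third}) and Gronwall's lemma now give
\[\E\,\tr\,e^{-\alpha N_\xi}\leq ne^{2\alpha^2\xi},\qquad\alpha>0.\]

Put
\[b=\frac{\sigma^2}{2},\qquad\tau=\frac{\sigma^4}{128\log(en/s)}\leq\frac{\sigma^2}{4}.\]
Let $0<\xi\leq\tau$ and let $m_\xi$ be the number of eigenvalues of $\Sigma_\xi$ below $b$. By the min-max principle, $N_\xi$ has at least $m_\xi$ eigenvalues below $-\sigma^2/4$. Choosing $\alpha=\sigma^2/(16\xi)$, we obtain
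\[\E\,m_\xi\leq ne^{2\alpha^2\xi-\alpha\sigma^2/4}=ne^{-\sigma^4/(128\xi)}\leq s.\]
Define $\widetilde\Sigma_\xi$ by raising these eigenvalues of $\Sigma_\xi$ to $b$, and let $\widetilde a_\xi=\int_0^\xi\widetilde\Sigma_\eta\,dW_\eta$. Since $a_0=o$, It\^o's isometry yields
\[\E|\widetilde a_\tau-a_\tau|^2\leq b^2\tau s.\]

The function $F=\dist(\cdot,K^\circ)$ is convex and $1$-Lipschitz, and $F(a_\tau)=0$. Let $u(\xi,x)=\E F(x+b\sqrt{\tau-\xi}\,G)$. This function is convex in $x$, and it solves $\partial_\xi u+\frac{b^2}{2}\Delta u=0$ for $\xi<\tau$. Thus the drift of $u(\xi,\widetilde a_\xi)$ is
\[\tfrac12\tr\big((\widetilde\Sigma_\xi^2-b^2I_n)\nabla^2u\big)\geq0.\]
It follows that
\[\E F(b\sqrt\tau\,G)=u(0,o)\leq\E F(\widetilde a_\tau)\leq b\sqrt{\tau s}.\]
Equivalently, $\E\,\dist(G,RK^\circ)\leq\sqrt s$ for $R=(b\sqrt\tau)^{-1}$. By Lemma \ref{bobkov}, $R\leq C\sqrt{\log(en/s)}$. To finish, note that $h(K\cap tB,G)\leq R+t\,\dist(G,RK^\circ)$.
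\end{proof}

\begin{satz}\label{upper}
For every $K\in\Ko$ there is $T\in\SL(n)$ such that, for all $1\leq k\leq n-1$,
\begin{equation}\label{up1}
M_{k,1}(TK)\leq C\lambda_{n,k}\,r(K),
\end{equation}
and, for all $1\leq k\leq n/2$,
\begin{equation}\label{up2}
M_{k,-n/2}(TK)\leq C\sqrt k\,r(K).
\end{equation}
\end{satz}
{\it Proof.} The body $K-K$ contains a translate of $K$, and $r(K-K)\leq4\,r(K)$. By homogeneity, it therefore suffices to treat an origin-symmetric $K$ in Gaussian position, with $T=I_n$.

Write $\lambda=\lambda_{n,k}$ and $t_j=2^j\lambda/\sqrt k$ for $j\geq0$. Lemma \ref{local} with $s=4^{-j}k$ gives
\begin{equation}\label{wj}
w(K\cap t_jB)\leq C\lambda\sqrt{1+j}.
\end{equation}
Let $m_j$ be the least number of balls of radius $t_j$ with centers in $K$ that cover $K$. Then $m_j=1$ for large $j$. By symmetry and convexity, for $x\in K$ and $t>0$,
\begin{equation}\label{piece}
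K\cap(x+tB)\subseteq x+2(K\cap tB).
\end{equation}
Cover $K$ by $m_{j+1}$ such pieces with $t=t_{j+1}$, and choose a maximal $t_j$-separated subset of each piece. By (\ref{wj}), (\ref{piece}) and (b) of Section 2,
\[\log m_j\leq\log m_{j+1}+C\,\frac{(2+j)\lambda^2}{t_j^2}=\log m_{j+1}+Ck\,(2+j)\,4^{-j}.\]
Summing over $j$ gives $m_0\leq e^{Ck}$. Hence, by (\ref{piece}), we have $r(K|E)\leq C\,r((K\cap t_0B)|E)$ for all $E\in\Gr$. Using (\ref{alek}), (\ref{wj}) and (\ref{rK}), we conclude that
\[M_{k,1}(K)\leq C\,M_{k,1}(K\cap t_0B)\leq C\lambda/\sqrt n\leq C\lambda\,r(K).\]

Now let $k\leq n/2$ and let $\Theta$ be a standard Gaussian $k\times n$ matrix. By Lemma \ref{bobkov}, all rows of $\Theta$ lie in $K^\circ$ with probability at least $e^{-Ckn}$. In this event $\Theta K\subseteq[-1,1]^k$, so $r(\Theta K)\leq C\sqrt k$. Lemma \ref{gauss} with $q=n/2$ gives
\[e^{-Ckn}(C\sqrt k)^{-kn/2}\leq\left(\frac{C}{\sqrt n\,M_{k,-n/2}(K)}\right)^{kn/2}.\]
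Together with (\ref{rK}), this proves (\ref{up2}).\hfill$\blacksquare$

\sect{Proof of the main results}

We first complete the proof of Theorem \ref{thm3} and then derive Theorems \ref{thm1} and \ref{thm2} from it.

\vspace{0.3cm}
\begin{proof}[Proof of Theorem \ref{thm3}]
We have $A_k\leq M_{k,-n/2}\leq M_{k,1}$. So, for $k\leq n/2$, the upper bound follows from Theorem \ref{upper} and the affine invariance in Theorem \ref{gmy}. For $k>n/2$ we have $\lambda_{n,k}\leq\sqrt2$, and (\ref{up1}) suffices.

The lower bound for simplices follows from Theorem \ref{simplex} and affine invariance. The cross-polytope $B_1^n=\conv\{\pm e_j\}$ contains $\Delta^n$, and $r(B_1^n)=2\,r(\Delta^n)$. This gives the remaining assertion.
\end{proof}

Theorem \ref{thm1} holds in a sharper form, in which a single valuation replaces the whole projection function.

\begin{satz}\label{single}
For every $L\in\Ko$ and $1\leq k\leq n-1$ there is a valuation $\phi$ of degree $k$ with a positive Crofton measure such that
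\[\phi(L)\leq(C\ell_{n,k}\,r(L))^k\qquad\mbox{and}\qquad\phi(K)\geq r(K)^k\quad\mbox{for all }K\in\Ko.\]
\end{satz}
\begin{proof}
By Lemma \ref{envelope}, there is a normalized $f$ with $\phi_f(L)=A_k(L)^k$, and $\phi_f(K)\geq A_k(K)^k$ for all $K\in\Ko$. Apply Theorem \ref{thm3} to $L$ and Theorem \ref{gmy} to $K$.
\end{proof}

Under the hypothesis of Theorem \ref{thm1} we have $\phi(K)\leq\phi(L)$, since the Crofton measure is positive. So Theorem \ref{thm1} follows.

\vspace{0.3cm}
\begin{proof}[Proof of Theorem \ref{thm2}]
The proof has two steps. We first find a polytope whose projections are large in a strong average sense. We then show that one small projection would force too many others to be small.

Let $g_1,\ldots,g_{3n}$ be independent standard Gaussian vectors in $\R^n$, and let $P=\conv\{\pm g_j\}$. Almost surely, $P\in\Ko$. For fixed $E\in\Gr$, the body $P|E$ is distributed as $\Theta B_1^{3n}$, where $\Theta$ is a standard Gaussian $k\times3n$ matrix. In $\R^{3n}$, Theorem \ref{simplex} gives
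\[M_{k,-2n}(B_1^{3n})\geq M_{k,-3n}(\Delta^{3n})\geq c\,\ell_{3n,k}/\sqrt{3n}\geq c\,\ell_{n,k}/\sqrt{3n}.\]
Apply Lemma \ref{gauss} in $\R^{3n}$ with $q=2n\leq3n-k$, and integrate over $E$. For an absolute constant $C_0$, this yields
\[\E\,M_{k,-2n}(P)^{-2kn}\leq(C_0/\ell_{n,k})^{2kn}.\]
By Markov's inequality, the estimate
\begin{equation}\label{good}
M_{k,-2n}(P)\geq\ell_{n,k}/(2C_0)
\end{equation}
fails with probability at most $4^{-kn}$. Also, $\PP(|g_j|^2>10n)\leq e^{-5n/2}\,2^{n/2}\leq e^{-2n}$. Since $\sum_{k\geq1}4^{-kn}+3ne^{-2n}<1$, we can fix a realization for which (\ref{good}) holds for all $1\leq k\leq n-1$ and $|g_j|^2\leq10n$ for all $j$. Lemma \ref{maurey} with $k=n$ then shows that $r(P)\leq C$.

Now fix $k$ and $E_0\in\Gr$. Write $\ell=\ell_{n,k}$ and $r(P|E_0)=\varepsilon\ell$. It remains to prove that $\varepsilon\geq c$, so we may assume $\varepsilon\leq1$. The properties of $P$ just listed are invariant under rotations, so we may also assume $E_0=\R^k\times\{o\}$. Let $z_j\in\R^{n-k}$ consist of the last $n-k$ coordinates of $g_j$. For every $k\times(n-k)$ matrix $X$,
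\begin{equation}\label{incl}
\Theta_XP\subseteq P|E_0+\conv\{\pm Xz_j\}.
\end{equation}

Consider the set of $k\times(n-k)$ matrices
\[\mathcal Y=\{Y:|Yz_j|^2\leq20k\mbox{ for }j=1,\ldots,3n\}.\]
If $Y$ has independent centered Gaussian entries of variance $1/n$, then $\E|Yz_j|^2\leq10k$. So each of the $3n$ constraints holds with probability at least $\frac12$. By (c) of Section 2, $\PP(Y\in\mathcal Y)\geq8^{-n}$. The density of $Y$ is at most $(n/2\pi)^{k(n-k)/2}$. Hence, by (\ref{Z}), the Lebesgue measure of $\mathcal Y$ satisfies
\begin{equation}\label{Y}
|\mathcal Y|\geq8^{-n}(2\pi/n)^{k(n-k)/2}\geq C^{-kn}Z_{n,k}.
\end{equation}

By (a) of Section 2, there is $T\in\SL(k)$ such that $T(P|E_0)$ is covered by $e^{Ck}$ balls of radius $\varepsilon\ell$. Let $X=\varepsilon T^{-1}Y$ with $Y\in\mathcal Y$. By (\ref{incl}),
\[T\Theta_XP\subseteq T(P|E_0)+\varepsilon\,\conv\{\pm Yz_j\}.\]
By Lemma \ref{maurey}, the right hand side is covered by $e^{Ck}$ balls of radius $C\varepsilon\ell$. Since $\det T=1$, it follows that $r(\Theta_XP)\leq C\varepsilon\ell$.

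The matrices $X$ of this form fill a set of measure $\varepsilon^{k(n-k)}|\mathcal Y|\geq\varepsilon^{kn}|\mathcal Y|$. For $q=2n$, the determinant factor in (\ref{chartf}) is at least $1$. So (\ref{good}), (\ref{chartf}) and (\ref{Y}) give
\[(2C_0/\ell)^{2kn}\geq M_{k,-2n}(P)^{-2kn}\geq C^{-kn}\,\varepsilon^{kn}\,(C\varepsilon\ell)^{-2kn}.\]
Thus $\varepsilon^{-kn}\leq C^{kn}$, which means that $\varepsilon\geq c$.
\end{proof}

Polarity transfers both theorems to central sections.

\begin{koro}
Let $1\leq k\leq n-1$ and let $K,L\in\Ko$ be origin-symmetric. If $\vol_k(K\cap E)\leq\vol_k(L\cap E)$ for all $E\in\Gr$, then $r(K)\leq C\ell_{n,k}\,r(L)$. The order $\ell_{n,k}$ is optimal, even when $L$ is a ball.
\end{koro}
\begin{proof}
Within $E$, the polar of $K\cap E$ is $K^\circ|E$. So the hypothesis and (\ref{bs}) imply $c\,r(L^\circ|E)\leq r(K^\circ|E)$ for all $E$. Theorem \ref{thm1} gives $r(L^\circ)\leq C\ell_{n,k}\,r(K^\circ)$, and a second application of (\ref{bs}) proves the inequality. For the polytope $P$ of Theorem \ref{thm2}, (\ref{bs}) shows that $r(P^\circ\cap E)\leq C\,r(P^\circ)/\ell_{n,k}$ for all $E\in\Gr$.
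\end{proof}

\sect{A reverse inequality for Minkowski valuations}

Fix a pole $\bar e\in S^{n-1}$ with stabilizer $\mathrm O(n-1)$. Schuster \bc{Schuster} proved that every smooth, translation invariant, $\mathrm O(n)$ equivariant and even Minkowski valuation $\Phi$ of degree $k\in\{1,\ldots,n-1\}$ has the form
\begin{equation}\label{rep}
h(\Phi K,\eta\bar e)=\frac1{\kappa_k}\int_{\Gr}\vol_k(K|\eta E)\,d\mu(E),\qquad\eta\in\mathrm O(n),
\end{equation}
with an $\mathrm O(n-1)$ invariant signed measure $\mu$. We consider Minkowski valuations, smooth or not, which satisfy (\ref{rep}) with a probability measure $\mu$. Up to normalization, these include the projection body operators of all orders and the even parts of the mean section operators (see \textbf{\cite[\textnormal{Section 6}]{Schuster}}).

\begin{satz}
Let $\Phi$ be a Minkowski valuation of degree $k\in\{1,\ldots,n-1\}$ which satisfies (\ref{rep}) with a probability measure $\mu$. For every $K\in\Ko$ there is $T\in\SL(n)$, independent of $\Phi$ and $k$, such that
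\[r(\Phi TK)^{1/k}\leq C\lambda_{n,k}\,r(K).\]
For every simplex $S\in\Ko$ we have $r(\Phi S)^{1/k}\geq c\,\ell_{n,k}\,r(S)$.
\end{satz}
\begin{proof}
Let $du$ denote the invariant probability measure on $S^{n-1}$. Integrating (\ref{rep}) over $\mathrm O(n)$ and using Urysohn's inequality gives
\[r(\Phi K)\leq\int_{S^{n-1}}h(\Phi K,u)\,du=M_{k,1}(K)^k.\]
So the first assertion follows from (\ref{up1}).

By (\ref{rep}), $\Phi K$ is origin-symmetric. As observed by Hofst\"atter, Kniefacz, and Schuster \bc{HKS}, its polar volume is controlled by the affine quermassintegral. Indeed, Jensen's inequality applied to (\ref{rep}) gives
\[r((\Phi K)^\circ)^n=\int_{S^{n-1}}h(\Phi K,u)^{-n}\,du\leq A_k(K)^{-kn}.\]
Hence $r(\Phi K)\geq A_k(K)^k$ by (\ref{bs}), and the second assertion follows from Theorem \ref{thm3}.
\end{proof}

For $k\geq\log(en/k)$ we have $\ell_{n,k}=\lambda_{n,k}$. In this range the first inequality therefore has the optimal order for each of these valuations.

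\begin{thebibliography}{99}
\footnotesize
\setlength{\itemsep}{0pt}

\bibitem{AGM} S. Artstein-Avidan, A. Giannopoulos, and V.D. Milman, \emph{Asymptotic geometric analysis, Part I}, Amer. Math. Soc., 2015.

\bibitem{Ball} K. Ball, \emph{Shadows of convex bodies}, Trans. Amer. Math. Soc. \textbf{327} (1991), 891--901.

\bibitem{BK} P. Bizeul and B. Klartag, \emph{Distances between non-symmetric convex bodies: optimal bounds up to polylog factors}, preprint, 2025.

\bibitem{Bobkov} S.G. Bobkov, \emph{On Milman's ellipsoids and $M$-position of convex bodies}, Contemp. Math. \textbf{545} (2011), 23--33.

\bibitem{BM} J. Bourgain and V.D. Milman, \emph{New volume ratio properties for convex symmetric bodies in $\R^n$}, Invent. Math. \textbf{88} (1987), 319--340.

\bibitem{BL} H.J. Brascamp and E.H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

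\bibitem{CP} B. Carl and A. Pajor, \emph{Gelfand numbers of operators with values in a Hilbert space}, Invent. Math. \textbf{94} (1988), 479--504.

\bibitem{CS} G. Chasapis and N. Skarmogiannis, \emph{Affine quermassintegrals of random polytopes}, J. Math. Anal. Appl. \textbf{479} (2019), 546--568.

\bibitem{DP} N. Dafnis and G. Paouris, \emph{Estimates for the affine and dual affine quermassintegrals of convex bodies}, Illinois J. Math. \textbf{56} (2012), 1005--1021.

\bibitem{Eldan} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{EL} R. Eldan and J. Lehec, \emph{Bounding the norm of a log-concave vector via thin-shell estimates}, Lecture Notes in Math. \textbf{2116}, Springer, 2014, 107--122.

\bibitem{GK} A. Giannopoulos and A. Koldobsky, \emph{Variants of the Busemann--Petty problem and of the Shephard problem}, Int. Math. Res. Not. (2017), 921--943.

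\bibitem{Gluskin} E.D. Gluskin, \emph{The diameter of the Minkowski compactum is roughly equal to $n$}, Funct. Anal. Appl. \textbf{15} (1981), 57--58.

\bibitem{GZ} P. Goodey and G. Zhang, \emph{Inequalities between projection functions of convex bodies}, Amer. J. Math. \textbf{120} (1998), 345--367.

\bibitem{Grinberg} E.L. Grinberg, \emph{Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies}, Math. Ann. \textbf{291} (1991), 75--86.

\bibitem{HKS} G.C. Hofst\"atter, P. Kniefacz, and F.E. Schuster, \emph{Affine quermassintegrals and even Minkowski valuations}, arXiv:2410.23720.

\bibitem{LV} Y.T. Lee and S.S. Vempala, \emph{Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing}, Ann. of Math. \textbf{199} (2024), 1043--1092.

\bibitem{Lutwak84} E. Lutwak, \emph{A general isepiphanic inequality}, Proc. Amer. Math. Soc. \textbf{90} (1984), 415--421.

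\bibitem{Lutwak88} E. Lutwak, \emph{Inequalities for Hadwiger's harmonic quermassintegrals}, Math. Ann. \textbf{280} (1988), 165--175.

\bibitem{LYZ} E. Lutwak, D. Yang, and G. Zhang, \emph{Orlicz projection bodies}, Adv. Math. \textbf{223} (2010), 220--242.

\bibitem{MY} E. Milman and A. Yehudayoff, \emph{Sharp isoperimetric inequalities for affine quermassintegrals}, J. Amer. Math. Soc. \textbf{36} (2023), 1061--1101.

\bibitem{Milman} V.D. Milman, \emph{In\'egalit\'e de Brunn--Minkowski inverse et applications \`a la th\'eorie locale des espaces norm\'es}, C. R. Acad. Sci. Paris \textbf{302} (1986), 25--28.

\bibitem{PPa} G. Paouris and R. Pathak, preprint on optimal mean width and metric entropy estimates for convex bodies, 2026 (cited from memory).

\bibitem{PP} G. Paouris and P. Pivovarov, \emph{Small-ball probabilities for the volume of random convex sets}, Discrete Comput. Geom. \textbf{49} (2013), 601--646.

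\bibitem{Petty} C.M. Petty, \emph{Projection bodies}, Proc. Colloquium on Convexity (Copenhagen, 1965), 1967, 234--241.

\bibitem{RS} C.A. Rogers and G.C. Shephard, \emph{Some extremal problems for convex bodies}, Mathematika \textbf{5} (1958), 93--102.

\bibitem{Royen} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. \textbf{48} (2014), 139--145.

\bibitem{Schneider67} R. Schneider, \emph{Zu einem Problem von Shephard \"uber die Projektionen konvexer K\"orper}, Math. Z. \textbf{101} (1967), 71--82.

\bibitem{SchneiderBook} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{Schuster} F.E. Schuster, \emph{Crofton measures and Minkowski valuations}, Duke Math. J. \textbf{154} (2010), 1--30.

\bibitem{Shephard} G.C. Shephard, \emph{Shadow systems of convex sets}, Israel J. Math. \textbf{2} (1964), 229--236.

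\bibitem{Szarek} S.J. Szarek, \emph{On Kashin's almost Euclidean orthogonal decomposition of $\ell_1^n$}, Bull. Acad. Polon. Sci. \textbf{26} (1978), 691--694.

\bibitem{Zhang} G. Zhang, \emph{Restricted chord projection and affine inequalities}, Geom. Dedicata \textbf{39} (1991), 213--222.

\end{thebibliography}

\end{document}
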